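\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\J{{\mathbb J}}
\newcommand\N{{\mathbb N}}
\renewcommand\P{{\mathbb P}}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\M{\mathrm{M}}
\newcommand\hhat{\hat h}
\newcommand\kbar{\overline{\kappa}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\rk{\operatorname{rk}}
\newcommand\codim{\operatorname{codim}}
\newcommand\jet{\operatorname{jet}}

\begin{document}

\title{The geometric part of the Dynamical Zilber--Pink Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
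Let $V$ be a subvariety of the moduli space of rational maps of degree $d$. A subvariety of $V$ is atypical if the number of new critical orbit relations on it exceeds its codimension. The Dynamical Zilber--Pink Conjecture predicts that the atypical subvarieties are not Zariski dense in $V$. We prove this, in every degree and dimension, for all atypical subvarieties other than points defined over $\Qbar$. In particular, the conjecture holds for every $V$ that is not defined over $\Qbar$.
\end{abstract}

\maketitle

\section{Introduction}

We prove the geometric part of the Zilber--Pink Conjecture for the moduli space $\M_d$ of rational maps of degree $d\ge2$. The terms are defined below, and Theorem~\ref{precise} gives a version for arbitrary marked points which includes a lower bound for heights.

\begin{theorem}\label{main}
Let $V\subset\M_d$ be an irreducible complex subvariety. There is a proper Zariski closed subset of $V$ containing every atypical subvariety of $V$ that is not a point defined over $\Qbar$.
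\end{theorem}

The problem belongs to the theory of unlikely intersections \cite{Zannier}. Baker and DeMarco \cite{BD} conjectured that a subvariety of $\M_d$ contains a dense set of post-critically finite (PCF) maps only if it is cut out by relations among critical orbits. This Dynamical Andr\'e--Oort Conjecture was proved for cubic polynomials by Ghioca and Ye \cite{GY} and by Favre and Gauthier \cite{FG1}, then for curves of polynomials \cite{FG2} and for all curves \cite{JX1}. Ji and Xie \cite{JX2} have recently proved it in general. These results concern parameters where critical points become preperiodic. The Zilber--Pink problem allows every kind of relation, including collisions $f^i(c)=f^j(c')$ between infinite orbits. Collisions do not produce points of small height, so arithmetic equidistribution does not apply to them.

Let $f$ be a rational map over an algebraically closed field of characteristic zero. Two non-preperiodic points $a,b$ are \emph{related} if the orbit of $(a,b)$ under $(f,f)$ is not Zariski dense in $\P^1\times\P^1$. This equivalence relation covers collisions and also the relations caused by symmetries. For an irreducible $Z\subset\M_d$, let $\rk Z$ be the number of classes of non-preperiodic critical points of the map at the generic point of $Z$. By \cite{MS}, this is the number of dynamically independent critical points on $Z$. An irreducible $Z\subset V$ is \emph{atypical} if
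\[
\rk V-\rk Z>\dim V-\dim Z .
\]
For example, suppose that $\rk V=2d-2$ and that $\Sigma$ is special, meaning $\rk\Sigma\le\dim\Sigma$. Then every component of $V\cap\Sigma$ of larger than expected dimension is atypical. By the \emph{Dynamical Zilber--Pink Conjecture} for $V$ we mean the assertion that the union of the atypical subvarieties is not dense in $V$. Its restriction to PCF points is the hard direction of the Baker--DeMarco conjecture.

As usual, call $Z\subset V$ \emph{optimal} if $\rk Z-\dim Z<\rk Y-\dim Y$ for all irreducible $Y$ with $Z\subsetneq Y\subset V$.

\begin{cor}\label{corollary}
Let $V\subset\M_d$ be an irreducible complex subvariety.
\begin{itemize}
\item[(1)] If $V$ is not defined over $\Qbar$, the Dynamical Zilber--Pink Conjecture holds for $V$.
\item[(2)] All but finitely many optimal subvarieties of $V$ are points defined over $\Qbar$.
\end{itemize}
\end{cor}

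We do not settle the remaining case, that of isolated atypical points on a variety defined over $\Qbar$. Theorem~\ref{main} is a dynamical counterpart of the geometric Zilber--Pink theorems for tori \cite{BMZ} and for variations of Hodge structure \cite{BKU}, which rest on Ax--Schanuel theorems. In dynamics, Ghioca and Nguyen \cite{GN} studied a Zilber--Pink problem for the periodic subvarieties of a fixed split polynomial map. DeMarco and Mavraki \cite{DM} determined when a fixed family of subvarieties of $(\P^1)^n$ has a dense set of special fibers. In Theorem~\ref{main} the map varies and the relations have unbounded degree.

Here is the precise version. We write $\hhat_Z$ for the canonical height over $\C(Z)$, normalized by the degree of $Z$ as in Section~\ref{heights}.

\begin{theorem}\label{precise}
Let $f$ be an algebraic family of rational maps of degree $d\geq 2$ over an irreducible complex affine variety $S$ of positive dimension. Assume that $S\to\M_d$ is generically finite and that $f$ is not a family of flexible Latt\`es maps. Let $a_1,\dots,a_n:S\to\P^1$ be marked points that are non-preperiodic and pairwise unrelated over $\C(S)$.

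Then there are $\eps>0$ and a proper closed subset $E\subset S$ with the following property. For every irreducible $Z\subset S$ of positive dimension with $Z\not\subset E$, at least $n-\codim Z$ of the marked points satisfy $\hhat_Z(a_j)\ge\eps$ and are pairwise unrelated over $\C(Z)$.
\end{theorem}

The part of this statement that counts only points of small height is essentially the non-degeneracy criterion of Ji and Xie \cite[Theorem 1.3]{JX2}. We use their criterion in the last section. Our main new ingredient is that high iterates of unrelated points satisfy no differential equation. Its simplest case is the following; see Theorem~\ref{independence} and Remark~\ref{fixed base}.

\begin{theorem}\label{simple}
In the setting of Theorem~\ref{precise}, let $\partial_1,\dots,\partial_m$ be the partial derivatives with respect to a transcendence basis of $\C(S)$. A nonzero polynomial over $\C(S)$ in the quantities $\partial^\alpha\big(f^\ell(a_j)\big)$ vanishes for only finitely many $\ell$.
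\end{theorem}

Differential equations for the iterates of a single polynomial were studied in \cite{BR}. Our use of jets is modelled on the proof of the Bloch--Ochiai theorem \cite{GG}. Differentiating in order to control unlikely intersections over function fields is an idea found in \cite{CZ,CGMM}. Filtering a variety by the degrees of its equations comes from \cite{CP,Walsh}. The proof uses ultrafilters and gives no bound for $E$ or $\eps$.

\medskip
\noindent{\bf Outline of the article}. Section~\ref{dynamics} bounds the periodic curves of $(f,f)$, and Section~\ref{jets} shows that the jets of an infinite critical orbit are Zariski dense. In Section~\ref{sequences} we place a variety $Z$ defined in degree $N$ inside a larger variety $Y$ defined in degree $o(N)$, which polynomials of degree $o(N)$ cannot distinguish from $Z$. Section~\ref{sec independence} proves that iterates of degree about $N$ are differentially independent on $Y$. In Section~\ref{sec transversality} we deduce that the new relations on $Z$ are transverse in $Y$: otherwise, differentiating along $Z$ would give an equation of too low a degree. Section~\ref{final} repeats this step and counts degrees.

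\section{Dynamics over function fields}\label{dynamics}

In this section we fix notation for heights and study the curves that carry relations.

\subsection{Degrees and heights}\label{heights}
Let $\xi$ be a tuple of rational functions on an irreducible variety. We write $(\xi)$ for its polar divisor on a normal projective model where $[1:\xi]$ is a morphism. These divisors are nef, and their intersection numbers do not depend on the model. We write $B\preceq B'$ if $B'-B$ is linearly equivalent to an effective divisor. Intersection numbers of nef divisors are monotone for $\preceq$.

Let $Y\subset\A^M_\C$ be irreducible of dimension $m\ge1$, and let $A$ be the polar divisor of the coordinates. Put
\[
h_Y(\xi)=\frac{(\xi)\cdot A^{m-1}}{\deg Y}.
\]
This is the Weil height of $[1:\xi]$ for a product formula on $\C(Y)$, so it extends to $\overline{\C(Y)}$. If the entries of $\xi$ are quotients of polynomials of degree at most $\lambda$ with a common denominator, then $h_Y(\xi)\le\lambda$.

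For $f\in\C(Y)(z)$ of degree $d$, put $\hhat_Y(a)=\lim d^{-\ell}h_Y(f^\ell(a))$. The difference $|\hhat_Y-h_Y|$ is bounded in terms of $d$ and the height of the coefficients of $f$. Suppose that $f$ is not isotrivial. Then $\hhat_Y$ vanishes only at preperiodic points \cite{Baker}. Moreover, $f$ has a non-preperiodic critical point unless it is a flexible Latt\`es map, by Thurston's theorem \cite{DH}.

\subsection{Periodic curves}
Let $K=\C(Y)$, let $f\in K(z)$ be non-isotrivial with a non-preperiodic critical point $c$, and let $\mathcal P$ be the set of all critical values of the iterates of $f$. Consider irreducible curves $X\subset\P^1\times\P^1$ over any algebraically closed extension of $K$.

We call $X$ a \emph{correspondence} if both projections $\pi_1,\pi_2$ are nonconstant on it. Its \emph{slope} $\deg\pi_1/\deg\pi_2$ is preserved by $(f,f)$. If $X$ is defined over $\overline K$, the quasi-equivalence of heights on a curve gives
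\begin{equation}\label{slope}
\hhat_Y(x)/\hhat_Y(y)\to\text{slope of }X\qquad\text{for }(x,y)\in X(\overline K),\ \hhat_Y(y)\to\infty .
\end{equation}
Two non-preperiodic points are related exactly when some iterate of the pair lies on a periodic correspondence. We call a correspondence \emph{postcritical} if for every large $i$ it contains a point $(x,f^i(c))$ with $x\in\mathcal P$.

\begin{lemma}\label{curves}
\begin{itemize}
\item[(1)] Postcritical correspondences are defined over $\overline K$, and at most $2d-2$ of them have a given slope.
\item[(2)] A periodic correspondence is postcritical. Its period is at most $2d-2$, and $\min(\deg\pi_1,\deg\pi_2)$ is bounded in terms of $d$.
\end{itemize}
\end{lemma}

Other bounds for periods appear in \cite{DM,Pak2}.

\begin{proof}
(1) A postcritical correspondence has infinitely many $\overline K$-points, so it is defined over $\overline K$. Let $\sigma$ be its slope. For large $i$ it contains a point $(f^l(c'),f^i(c))$ with $c'$ critical, and $d^{l-i}\hhat_Y(c')/\hhat_Y(c)\to\sigma$ by \eqref{slope}. These ratios lie in a set with no positive accumulation point, so they equal $\sigma$ for large $i$. Thus $l$ is determined by $i$, $c'$ and $\sigma$, which leaves at most $2d-2$ possible points for each $i$. Among $2d-1$ postcritical correspondences of slope $\sigma$, two therefore share infinitely many points and coincide.

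(2) Let $p$ be the period and $F=f^p$. The normalization of $X$ has a self-map $g$ of degree $d^p$ with $\pi_j\circ g=F\circ\pi_j$. Take $i\ge1$ so large that $v=f^i(c)$ is not a critical value of $\pi_2$. For large $l$, the point $v$ is a critical value of $F^l\circ\pi_2=\pi_2\circ g^l$. Hence $v=\pi_2(g^l(w))$ for a critical point $w$ of $g^l$. This $w$ is not preperiodic, so its backward orbit is infinite. Replacing $w$ by a preimage and increasing $l$, we may assume that $\pi_1$ is unramified at $w$. Since $F^l\circ\pi_1=\pi_1\circ g^l$ is ramified at $w$, we get $\pi_1(g^l(w))\in\mathcal P$. So $X$ is postcritical, and (1) applied to its cycle gives $p\le2d-2$.

As $g$ has a non-preperiodic critical point, $X$ is rational and $g$ is not a power, Chebyshev or Latt\`es map. For such $g$, Pakovich \cite[Theorem 1.1]{Pak1} proved that every semiconjugacy from $g$ to a rational map has the form $u\circ g^k$, with $k\ge0$ and $\deg u$ bounded in terms of $\deg g$. Write $\pi_j=u_j\circ g^{k_j}$. Since $(\pi_1,\pi_2)$ is birational onto $X$, one of $k_1,k_2$ is zero.
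\end{proof}

\section{Jets of a critical orbit}\label{jets}

In this section $\kappa$ is a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_m$, and $f\in\kappa(z)$ has degree $d$. We include $0$ in $\N$.

\subsection{The action on jets}
A \emph{lower set} in $\N^m$ is a subset that is closed downwards for the coordinatewise order. For a finite nonempty lower set $\Gamma$, let $\J_\Gamma$ be the affine space of truncated series $\xi=\sum_{\alpha\in\Gamma}\xi_\alpha\tau^\alpha/\alpha!$. We call $\xi_0$ the \emph{base point}. The map $\jet(x)=\sum_{\alpha\in\Gamma}\partial^\alpha x\,\tau^\alpha/\alpha!$ is a ring homomorphism. Applying it to the coefficients of $f$ gives a rational self-map $\phi$ of $\J_\Gamma$ with $\phi(\jet x)=\jet f(x)$. For $\alpha\ne0$, the chain rule gives
\begin{equation}\label{triangular}
\phi^k(\xi)_\alpha=(f^k)'(\xi_0)\,\xi_\alpha+\big(\text{a polynomial in the }\xi_\beta,\ 0<\beta<\alpha\big).
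\end{equation}
This polynomial has degree at most $|\alpha|$, and its coefficients are rational functions of $\xi_0$ of degree $O(d^k)$. So $\phi^k$ is an isomorphism on the fiber over any base point that is neither a pole nor a critical point of $f^k$. We also write $\phi$ for the diagonal action on $\J=\J_{\Gamma_1}\times\dots\times\J_{\Gamma_n}$.

\begin{lemma}\label{degrees}
Let $\xi^0,\xi^1,\dots$ be points of $\J$ over an extension of $\kappa$, with $\phi(\xi^{k+1})=\xi^k$. Suppose that the base points $x_{1,k},\dots,x_{n,k}$ of each $\xi^k$ are not critical. Let $X_k$ be the locus of $\xi^k$ over $\kappa$, and let $r=\dim X_0$. Then $\kappa(\xi^k)=\kappa(\xi^0,x_{1,k},\dots,x_{n,k})$ has degree $\Delta_k\le d^{kn}$ over $\kappa(\xi^0)$. There is a constant $C$ independent of $k$ such that
\[
\deg X_k\le C\Delta_k,\qquad\text{and}\qquad (x_{1,k})\cdot(\xi^k)^{r-1}\le Cd^{-k}\Delta_k\quad\text{if }r\ge1 .
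\]
\end{lemma}

\begin{proof}
Invert \eqref{triangular}. Each coordinate of $\xi^k$ becomes a polynomial of bounded degree in $\xi^0$, whose coefficients are rational functions of degree $O(d^k)$ in the $x_{j,k}$. This proves the first assertion. Since $d^k(x_{j,k})$ is linearly equivalent to $(x_{j,0})$, it also gives $(\xi^k)\preceq C'(\xi^0)$ on $X_k$, with $C'$ independent of $k$. Both bounds now follow from the projection formula.
\end{proof}

\subsection{Density}
We say that $f$ is \emph{effective} if there is no identity
\begin{equation}\label{trivial deformation}
\partial f=f'\theta-\theta\circ f
\end{equation}
with $\partial=\sum b_i\partial_i$, $(b_i)\in\kappa^m\smallsetminus\{0\}$, and $\theta(z)\,d/dz$ a holomorphic vector field on $\P^1$. Here $\partial$ acts on the coefficients of $f$.

\begin{prop}\label{density}
Suppose that $\kappa$ is algebraically closed and that $f$ is effective. Let $c$ be a non-preperiodic critical point whose grand orbit avoids $\infty$. Then the points $\jet f^i(c)$, $i\ge1$, are Zariski dense in every $\J_\Gamma$.
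\end{prop}

\begin{proof}
Take a minimal $\Gamma$ for which this fails; then $\Gamma\ne\{0\}$. The closures of the tails of the sequence stabilize at a closed set $G$. Every component of $G$ dominates the $\xi_0$-line, and $\phi$ permutes the components, preserving dimensions. By the minimality of $\Gamma$, some component is a hypersurface. Let $Q\in\kappa(\xi_0)[\xi_\alpha:\alpha\ne0]$ be a reduced equation for the union of the hypersurface components. Then $Q$ divides $Q\circ\phi$. By \eqref{triangular}, these two polynomials have the same leading monomial for a suitable lexicographic order. Hence
\begin{equation}\label{semi}
Q\circ\phi=\lambda Q,\qquad\lambda\in\kappa(\xi_0).
\end{equation}

Now let $Q\notin\kappa(\xi_0)$ be any polynomial of least degree satisfying an identity \eqref{semi}. Among its variables choose $\xi_\alpha$ with $|\alpha|$ maximal. By \eqref{triangular}, $\partial Q/\partial\xi_\alpha$ satisfies \eqref{semi} with factor $\lambda/f'$, so it lies in $\kappa(\xi_0)$. Dividing by it, we may assume that $\partial Q/\partial\xi_\alpha=1$, and then $\lambda=f'$.

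Choose $p$ in the backward orbit of $c$ and $v=f^i(p)$ in the strict forward orbit of $c$, so that neither is a pole of a coefficient of $Q$. Write $f^i(z)-v=(z-p)^eu(z)$, with $e\ge2$ and $u(p)\ne0$. For a jet $\eta$ and a scalar $s$ we have
\[
\phi^i(\jet p+s\eta)=\jet v+s^e\eta^e\jet u(p)+O(s^{e+1})
\]
and
\[
Q\big(\phi^i(\jet p+s\eta)\big)=(f^i)'(p+s\eta_0)\,Q(\jet p+s\eta).
\]
Let $L$ be the differential of $Q$ at $\jet v$. Comparing the coefficients of $s^e$ shows that the polynomial $L(\eta^e\jet u(p))$ is divisible by $\eta_0^{e-1}$. Write $\eta=\eta_0+\mu$, with $\mu$ in the maximal ideal $\mathfrak m=(\tau_1,\dots,\tau_m)$. The coefficient of $\eta_0^{e-2}$ gives $L(\mu^2\jet u(p))=0$. The squares $\mu^2$ span $\mathfrak m^2$ and $\jet u(p)$ is a unit, so $L(\mathfrak m^2)=0$. As $L(\tau^\alpha)\ne0$, we conclude that $|\alpha|=1$.

So $Q$ involves only variables of order one. As above, each partial derivative $b_i$ of $Q$ lies in $\kappa(\xi_0)$. It satisfies $b_i\circ f=b_i$, so it is constant. Thus $Q=\sum b_i\xi_{e_i}+\theta(\xi_0)$, and \eqref{semi} is the identity \eqref{trivial deformation} with a meromorphic vector field $\theta$.

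The left side of \eqref{trivial deformation} is a holomorphic section of $f^*T\P^1$. Hence every preimage of a pole of $\theta$ of maximal order is unramified and is again a pole of that order. This is impossible for a finite nonempty set, as $d\ge2$. So $\theta$ is holomorphic, contrary to the hypothesis.
\end{proof}

\section{Sequences of subvarieties}\label{sequences}

In this section we set up the comparison between a subvariety and its equations of low degree.

\subsection{Degrees of equations}
For an irreducible $Y\subset\A^M$, let $\delta(Y)$ be the least $\delta\ge1$ such that $Y$ is a component of the zero set of some polynomials of degree at most $\delta$. Recall that $Y$ is exactly the zero set of polynomials of degree at most $\deg Y$. Let $\mathrm{HF}_Y(\lambda)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $\lambda$. By Chardin \cite{Chardin} and Chardin--Philippon \cite[Corollaire 3]{CP}, there is $C_M>0$ depending only on $M$ with
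\begin{align}
\mathrm{HF}_Y(\lambda)&\le C_M\,\lambda^{\dim Y}\deg Y&&(\lambda\ge1),\label{upper}\\
\mathrm{HF}_Y(\lambda)&\ge C_M^{-1}\lambda^{\dim Y}\deg Y&&(\lambda\ge2M\delta(Y)).\label{lower}
\end{align}

\begin{lemma}\label{gradients}
The polynomials of degree at most $M\delta(Y)$ that vanish on $Y$ generate its ideal at its generic point.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal sheaf on $\P^M$ generated by the forms of degree $\delta=\delta(Y)$ vanishing on $Y$. We may assume $Y\ne\A^M$. Let $\gamma\le M$ be the log canonical threshold of $\mathfrak a$ at the generic point of $Y$. At that point the multiplier ideal $\mathcal J(\mathfrak a^\gamma)$ is proper and radical, so it is the ideal of $Y$. By Nadel vanishing \cite[\S9.4]{Lazarsfeld}, $\mathcal J(\mathfrak a^\gamma)(l)$ has no higher cohomology for $l\ge\gamma\delta-M$. So $\mathcal J(\mathfrak a^\gamma)$ is $M\delta$-regular, and is generated by its sections of degree $M\delta$.
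\end{proof}

\begin{lemma}\label{bezout}
Let $Z\subset Y\subset\A^M$ be irreducible, of dimensions $s$ and $s+e$. Suppose that $Z$ is a component of the zero set on $Y$ of $G_1,\dots,G_e$, where $G_i$ is a polynomial of degree at most $\lambda$ in a subtuple $z_i$ of the coordinates. If $\eta_1,\dots,\eta_s$ are tuples of functions regular at the generic point of $Z$, then
\[
(\eta_1)\cdots(\eta_s)\cdot Z\le\lambda^e\,(\eta_1)\cdots(\eta_s)(z_1)\cdots(z_e)\cdot Y.
\]
\end{lemma}

\begin{proof}
Pass to the closure of the graph of all the maps $[1:\eta_i]$ and $[1:z_i]$. There $G_i$ is a section of $\lambda(z_i)$. Intersect with these sections in turn, each time keeping one component that contains $Z$. Each intersection is proper, and the discarded components contribute non-negatively by nefness.
\end{proof}

\subsection{Hulls}
Fix a non-principal ultrafilter on $\N$. From now on varieties, polynomials and numbers may depend on an index $\nu$, which we usually omit. Statements about them are meant for almost all $\nu$, and limits are taken along the ultrafilter. \emph{Fixed} means independent of $\nu$. The constants in $\ll$, $\asymp$ and $O(\cdot)$ are fixed, and so is $M$.

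\begin{lemma}\label{hull}
Let $Z\subset\A^M$ be a sequence of irreducible varieties of positive dimension with $N=\delta(Z)\to\infty$. There are a fixed $\eps_0>0$ and a sequence of irreducible varieties $Y\supsetneq Z$ such that:
\begin{itemize}
\item[(1)] $\delta(Y)=o(N)$;
\item[(2)] every polynomial of degree at most $\eps_0N$ vanishing on $Z$ vanishes on $Y$;
\item[(3)] $\deg Z\gg N^e\deg Y$, where $e=\dim Y-\dim Z$;
\item[(4)] $h_Z(x)\ll h_Y(x)$, uniformly for $x$ regular at the generic point of $Z$.
\end{itemize}
\end{lemma}

We call $Y$ a \emph{hull} of $Z$.

\begin{proof}
For fixed $\eps\in(0,1)$, let $W_\eps$ be the zero set of the polynomials of degree at most $\eps N$ vanishing on $Z$. Let $m(\eps)$ be the largest dimension of a component of $W_\eps$ containing $Z$. Then $\dim Z<m(\eps)\le M$. Being monotone, $m(\eps)$ is constant on some interval $(0,\eps_0]$. Let $Y\supset Z$ be a component of $W_{\eps_0}$ of dimension $m(\eps_0)$. It is a component of $W_\eps$ for every fixed $\eps\le\eps_0$, which gives (1) and (2).

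By (2), the Hilbert functions of $Y$ and $Z$ agree at $\lfloor\eps_0N\rfloor$. So (3) follows from \eqref{upper} and \eqref{lower}. Finally, $Z$ is a component of the zero set on $Y$ of $e$ general polynomials of degree at most $N$ vanishing on $Z$. Lemma~\ref{bezout} and (3) give (4).
\end{proof}

\subsection{Admissible sequences}\label{admissible}
Let $S,f,a_1,\dots,a_n$ be as in Theorem~\ref{precise}, and let $t$ be the coordinates of $S$. Replacing $S$ by an affine open subset changes the heights $h_Z$ only by bounded factors. So we may assume the following.
\begin{itemize}
\item $S$ is smooth, and $f$ and the $a_j$ have homogeneous coordinates in $\C[S]$ without common zeros.
\item No member of the family is a flexible Latt\`es map, and \eqref{trivial deformation} holds for no nonzero tangent vector $\partial$ to $S$.
\end{itemize}
The last condition can be arranged because the conjugation map $S\times\mathrm{PGL}_2\to\mathrm{Rat}_d$ is generically finite, hence generically an immersion. Fix a non-preperiodic critical point $c$ over $\overline{\C(S)}$. After a very general constant conjugation, $\infty$ is neither preperiodic nor in the grand orbit of $c$.

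Let $\A^M$ have the coordinates $t$ and possibly others. A sequence of irreducible varieties $Y\subset\A^M$ of dimension $m\ge1$ is \emph{admissible} if
\begin{itemize}
\item $t$ maps $Y$ birationally to a subvariety of $S$;
\item no fixed nonzero element of $\C[S]$ vanishes on $Y$;
\item no iterate $f^\ell(a_j)$ is identically $\infty$ on $Y$.
\end{itemize}
Let $U_Y$ be the ultraproduct of the fields $\overline{\C(Y_\nu)}$. It contains $\overline{\C(S)}$, and each element of this subfield has height $O(1)$. In particular $\hhat_Y=h_Y+O(1)$. We call $a_j$ \emph{small} on $Y$ if $\hhat_Y(a_j)\to0$. Otherwise $\hhat_Y(a_j)\asymp1$, and we call it \emph{large}. Points are \emph{related on $Y$} if they are related over $\C(Y_\nu)$ for almost all $\nu$. The degree of the relation may grow with $\nu$.

\subsection{Functions of low degree}\label{low}
Let $Y$ be admissible, and let $N$ satisfy $\delta(Y)=o(N)$. Let $\kappa\subset U_Y$ be the field of quotients of polynomials of degree $o(N)$ on $Y$. It contains $\C(S)$, and each element of its algebraic closure $\kbar\subset U_Y$ has height $o(N)$.

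By Lemma~\ref{gradients}, there are $M-m$ polynomials of degree $o(N)$ vanishing on $Y$ whose Jacobian matrix has a maximal minor $J$ that is nonzero on $Y$. Let $\partial_1,\dots,\partial_m$ be the partial derivatives on $Y$ with respect to the $m$ coordinates complementary to this minor. By Cramer's rule, $J\partial_i$ is a polynomial vector field of degree $o(N)$. So $\kappa$ and $\kbar$ are differential fields. A nonzero combination of the $\partial_i$ gives a nonzero tangent vector to $S$, so $f$ is effective over $\kbar$.

Choose $\ell$ with $d^\ell\asymp N$, and for fixed $k\ge0$ put
\[
x_{j,k}=f^{\ell-k}(a_j)\in U_Y,\qquad\text{so that }f(x_{j,k+1})=x_{j,k}.
\]
Given fixed finite lower sets $\Gamma_j$, let $\xi^k=(\jet x_{j,k})_j\in\J$. There is a constant $C$, independent of $k$, such that for every fixed $k$:
\begin{itemize}
\item[(A)] the coordinates of $\xi^k$ are quotients of polynomials of degree at most $Cd^{-k}N$, with a common denominator;
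\item[(B)] $h_Y(x_{j,k})\ge C^{-1}d^{-k}N$ if $a_j$ is large on $Y$.
\end{itemize}
Indeed, $x_{j,k}$ is a quotient of polynomials in $t$ of degree $O(d^{\ell-k})$. Each differentiation multiplies the degree by a bounded factor and adds $o(N)$. This gives (A), and (B) follows from $\hhat_Y=h_Y+O(1)$.

\section{Differential independence of iterates}\label{sec independence}

In this section we prove the general form of Theorem~\ref{simple}. We keep the notation of Section~\ref{low}.

\begin{theorem}\label{independence}
Suppose that $a_1,\dots,a_n$ are large on $Y$. Then one of the following holds.
\begin{itemize}
\item[(1)] The elements $\partial^\alpha x_{j,0}$, for $1\le j\le n$ and $\alpha\in\N^m$, are algebraically independent over $\kbar$.
\item[(2)] There are $j\ne j'$ such that, for every fixed $k$, the point $(x_{j,k},x_{j',k})$ lies on a periodic correspondence defined over $\overline{\C(S)}$.
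\end{itemize}
\end{theorem}

Assume that both alternatives fail. We will show that the locus of $\xi^k$ has too large a degree to be compatible with (A) and (B). All loci in this section are taken over $\kbar$. This field is algebraically closed and has the cardinality of $\C$. We identify it abstractly with $\C$ when solving polynomial equations.

\subsection{A minimal equation}
Put $D=\partial_1$, and write indices as $(a,\beta)\in\N\times\N^{m-1}$. Choose a minimal collection of finite lower sets $B_j\subset\N^{m-1}$ such that the elements $\partial^\beta x_{j,0}$, $\beta\in B_j$, satisfy a nontrivial ordinary differential equation with respect to $D$ over $\kbar$. Discard the indices $j$ with $B_j$ empty, and continue to write $n$ for the number that remain.

Choose a maximal element $\beta_j$ of each $B_j$, and let $z_j$ be the unknown corresponding to $\partial^{\beta_j}x_{j,0}$. Deleting any $z_j$ leaves a differentially independent family. By Ritt's description of prime differential ideals of codimension one \cite[Chapter II]{Ritt}, the ideal of all equations is the general component of an irreducible differential polynomial $P$. In particular:
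\begin{quote}
if an unknown $z$ occurs in $P$, then every equation whose order in $z$ is at most that of $P$ is divisible by $P$.
\end{quote}
Every $z_j$ occurs in $P$. Let $\rho_j$ be its order, and put
\[
\alpha_j=(\rho_j,\beta_j),\qquad P_j=\partial P/\partial(D^{\rho_j}z_j).
\]
There are two cases.

\emph{Case I: all $\alpha_j$ are zero.} Then $P$ is a polynomial in $x_{1,0},\dots,x_{n,0}$ involving each of them. We have $n\ge2$ by (B).

\emph{Case II: some $\alpha_j$ is nonzero.} We renumber so that $\alpha_1\ne0$. By the quoted property, $x_{1,0},\dots,x_{n,0}$ are algebraically independent.

Fix $s\ge n+\operatorname{ord}P$. Let $\Gamma_j=\{0,\dots,s\}\times B_j$, but remove from $\Gamma_1$ the indices $(a,\beta_1)$ with $a\ge\rho_1+n$. These are lower sets. Let $X_k\subset\J$ be the locus of $\xi^k$, and let $\Delta_k$ be its degree over $X_0$. Then
\begin{equation}\label{equations}
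X_0\cap\{P_1\ne0\}=\{P=DP=\dots=D^{n-1}P=0,\ P_1\ne0\}.
\end{equation}
Indeed, the right side is a graph over an open subset of the hypersurface $P=0$, so it is irreducible of codimension $n$. It contains $\xi^0$, and the coordinates of $\xi^0$ other than the last $n$ derivatives of $z_1$ are independent.

We may \emph{shift} any one of the sequences, replacing $x_{j,k}$ by $x_{j,k+k_0}$ for a fixed $k_0$. This preserves (A) and (B). By Lemma~\ref{degrees}, it does not change which lower sets of derivatives are dependent. So it changes $P$, but it preserves the $B_j$, the $\rho_j$, the order of $P$ and the division into cases. We make two shifts.

First, in Case I let $\Sigma_k\subset\A^n$ be the locus of $(x_{j,k})_j$, and suppose that $n=2$. The closures of the $\Sigma_k$ are correspondences of the same slope, each mapping onto the preceding one. If infinitely many were postcritical, Lemma~\ref{curves} would show that one of them occurs infinitely often. Then all would be periodic, giving alternative (2). So after shifting both sequences, $\Sigma_0$ is not postcritical. A further shift of the second sequence preserves this property, since $(\mathrm{id},f)$ maps postcritical correspondences to postcritical ones.

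Second, let $I=\{2,\dots,n\}$ in Case I and $I=\{1,\dots,n\}$ in Case II. Put $F_k=\kbar(\xi^0)(x_{j,k}:j\in I)$. Extend the independent elements $x_{j,0}$, $j\in I$, by a tuple $w$ to a transcendence basis of $F_0$. The degree of $F_k$ over $\kbar(w)(x_{j,k}:j\in I)$ is non-increasing in $k$, hence eventually constant. After shifting the sequences with $j\in I$, we therefore have
\begin{equation}\label{irreducible}
[F_k:F_0]=d^{k|I|}\qquad\text{for all }k .
\end{equation}

\subsection{A lower bound for the degree}
Let $\mathcal O=\{f^i(c):i\ge1\}$. For $v=f^i(c)\in\mathcal O$ and $k\ge i$, put $\mathcal C_k(v)=f^{-(k-i)}(c)$. This is a set of critical points of $f^k$ lying over $v$. An orbit ending at $c$ meets each critical point at most once, so the local degrees over $c$ are bounded. Hence
\begin{equation}\label{many}
\#\mathcal C_k(v)\gg d^k,
\end{equation}
with a constant depending on $v$ but not on $k$.

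\begin{lemma}\label{good point}
In Case I there is $v\in\Sigma_0$ with $(P_1\cdots P_n)(v)\ne0$, $v_1\notin\mathcal P$ and $v_2,\dots,v_n\in\mathcal O$.
\end{lemma}

\begin{proof}
If $n=2$, this holds because $\Sigma_0$ is not postcritical. Let $n\ge3$. By Lemma~\ref{curves}, only finitely many postcritical correspondences have degree at most $\deg P$. Since $P$ is irreducible and involves all the variables, for general $(v_3,\dots,v_n)$ the curve $P(\cdot,\cdot,v_3,\dots,v_n)=0$ contains none of them. It also has no component on which $P_1\cdots P_n$ vanishes. We can choose such $v_3,\dots,v_n$ in the infinite set $\mathcal O$. Any component of the resulting curve is a correspondence that is not postcritical, and we conclude as for $n=2$.
\end{proof}

\begin{lemma}\label{growth}
For large $k$ we have $\deg X_k\gg\Delta_k$, with a constant independent of $k$.
\end{lemma}

\begin{proof}
Write points of $\J$ as $(y,w)$, where $y=(y_1,\dots,y_n)$ are the base points and $w$ denotes the other coordinates. Put
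\[
g=(f^k)',\qquad E_q=(D^qP)\circ\phi^k,\qquad \Pi=g(y_1)\cdot(P_1\cdots P_n)\circ\phi^k .
\]
We will find one value of $w$ over which $X_k$ has $\gg\Delta_k$ isolated points. B\'ezout's theorem then gives the lemma.

\emph{Step 1. For some $w$, the system
\begin{equation}\label{first system}
E_0=g(y_2)=\dots=g(y_n)=0
\end{equation}
has $\gg\Delta_k$ isolated solutions $y$ with $\Pi\ne0$. In Case I they lie on $\Sigma_k$.}

In Case I, take $v$ from Lemma~\ref{good point} and any $w$. By \eqref{equations}, $X_0$ is a trivial bundle of affine spaces over $\Sigma_0\cap\{P_1\ne0\}$. So $\Sigma_k\to\Sigma_0$ has degree $\Delta_k$. Let $\Sigma'_k$ be the preimage of $\Sigma_0$ under $(\mathrm{id},f^k,\dots,f^k)$. It is irreducible by \eqref{irreducible}, so $\Sigma_k\to\Sigma_k'$ has degree $\Delta_kd^{-k(n-1)}$.

Take $p_j\in\mathcal C_k(v_j)$ for $j\ge2$. The point $(v_1,p_2,\dots,p_n)$ is a smooth point of $\Sigma'_k$, because $P_1(v)\ne0$. Since $v_1\notin\mathcal P$, the map $f^k$ is unramified over $v_1$. Also $f^k(\infty)\ne v_1$ for large $k$. Hence exactly $\Delta_kd^{-k(n-1)}$ points of $\Sigma_k$ lie over this point. They solve \eqref{first system} with $\Pi\ne0$, and \eqref{many} gives the count.

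In Case II, put $z=D^{\rho_1}z_1$. Let $R$ be the product of the leading coefficient of $P$ and the resultant of $P$ and $P_1\cdots P_n$, both taken with respect to $z$. Then $R$ is a nonzero polynomial. By Proposition~\ref{density}, there is $v\in\mathcal O^n$ with $(PR)(\jet v)\ne0$. For $p\in\prod_j\mathcal C_k(v_j)$ we have $\phi^k(\jet p)=\jet v$. So a general $w$ satisfies $(PR)(\phi^k(p,w))\ne0$ for all these $p$ at once.

Now add a number $T$ to the coordinate of $w$ of index $\alpha_1$ in the first factor. By \eqref{triangular} and the maximality of $\beta_1$, the only variable of $P$ affected is $z$, which increases by $\zeta=g(y_1)T$. Set $y_j=p_j$ for $j\ge2$, and regard $E_0$ as a function of $(y_1,\zeta)$. At $y_1=p_1$ it is a nonconstant polynomial in $\zeta$. By the choice of $w$, it has a nonzero root at which $P_1\cdots P_n\ne0$. This root is simple, so it extends to a holomorphic function $\zeta(y_1)$ near $p_1$. Since $g(p_1)=0$, for large $T$ the equation $g(y_1)=\zeta(y_1)/T$ has an isolated solution close to $p_1$, and $\Pi\ne0$ there. We obtain one solution of \eqref{first system} near each $p$, hence $\gg d^{kn}=\Delta_k$ solutions in all.

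\emph{Step 2. For $j=2,\dots,n$ in turn, we replace the equation $g(y_j)=0$ by $E_{j-1}=0$.}

Let $T$ be the coordinate of $w$ of index $(\rho_j+j-1,\beta_j)$ in the $j$-th factor. By \eqref{triangular} and the maximality of $\beta_j$, the functions $E_0,\dots,E_{j-2}$ and $\Pi$ do not depend on $T$, while
\[
E_{j-1}=T\,g(y_j)\,(P_j\circ\phi^k)+(\text{terms independent of }T).
\]
As $T\to\infty$, the function $E_{j-1}/T$ converges near each of our solutions to $g(y_j)$ times a unit. An isolated zero of $n$ holomorphic functions of $n$ variables persists under small perturbations. So for large $T$, each solution is replaced by an arbitrarily close isolated solution of the new system, still with $\Pi\ne0$.

In the end we have a value of $w$ and $\gg\Delta_k$ isolated solutions $y$ of $E_0=\dots=E_{n-1}=0$, all with $\Pi\ne0$.

\emph{Step 3. These points $(y,w)$ lie on $X_k$.}

Consider the Jacobian matrix of $E_0,\dots,E_{n-1}$ with respect to the coordinates of indices $(\rho_1+q,\beta_1)$, $0\le q<n$, in the first factor. It is triangular, with diagonal entries $g(y_1)(P_1\circ\phi^k)\ne0$. So the germ $\mathcal E$ of the zero set at $(y,w)$ is smooth, and $y_2,\dots,y_n$ belong to a system of local coordinates on it. Thus no base point is critical on a dense open part of $\mathcal E$. By \eqref{equations}, $\phi^k$ maps $\mathcal E$ into $X_0$.

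Away from critical base points, $\phi^k$ is the \'etale base change of $(f^k,\dots,f^k)$. In Case II, the preimage of $X_0$ there is irreducible by \eqref{irreducible}. In Case I, the preimage of $\Sigma_0$ is smooth at the points of Step 1, so it coincides with $\Sigma_k$ near them. Hence $\mathcal E$ lies over $\Sigma_k$. The part of the preimage of $X_0\cap\{P_1\neq0\}$ over $\Sigma_k$ is a bundle of affine spaces, so it too is irreducible. In both cases $\mathcal E\subset X_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{independence}}
Let $r=\dim X_0\ge1$. By Lemmas~\ref{degrees} and~\ref{growth},
\[
(\xi^k)^r\gg d^k\,(x_{1,k})\cdot(\xi^k)^{r-1}\qquad\text{on }X_k.
\]
Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld} says that a difference $B-B'$ of nef divisors is big when $B^r>rB^{r-1}B'$. So $(\xi^k)-b_k(x_{1,k})$ is big for an integer $b_k\gg d^k$.

Hence there are $l\ge1$ and a nonzero $G\in\kbar(\xi^k)$ such that $G$ and $Gx_{1,k}^{lb_k}$ both have poles bounded by $l(\xi^k)$. Each of these two functions satisfies a monic equation $G^e+A_1G^{e-1}+\dots+A_e=0$, where $A_i$ is a polynomial over $\kbar$ of degree at most $il$ in $\xi^k$. The finitely many coefficients have height $o(N)$. Estimating both functions at each place and using the product formula, we obtain
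\[
b_k\,h_Y(x_{1,k})\le h_Y(\xi^k)+o(N).
\]
By (A) and (B), this gives $b_k\le C^2$, which is false for large $k$. \qed

\begin{remark}\label{fixed base}
To deduce Theorem~\ref{simple}, shrink $S$ so that the given transcendence basis is among its coordinates. Take $Y_\nu=S$ and $N=d^\ell$, where $\ell\to\infty$ runs through the supposed solutions. Alternative (2) is excluded by hypothesis, and alternative (1) gives a contradiction.
\end{remark}

\section{Transversality of orbit relations}\label{sec transversality}

In this section we apply Theorem~\ref{independence} twice. It first bounds the degree of any relation in terms of the variety on which it holds.

\begin{lemma}\label{relation degree}
Let $Z$ be admissible, and let $a,b$ be marked points that are large and related on $Z$. Then for some $\ell$ with $d^\ell\ll\delta(Z)$, the point $(f^\ell(a),f^\ell(b))\in U_Z^2$ lies on a periodic correspondence defined over $\overline{\C(S)}$.
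\end{lemma}

\begin{proof}
For each $\nu$, let $\ell$ be minimal such that the point lies on a periodic correspondence $X_\nu$ over $\overline{\C(Z_\nu)}$. By \eqref{slope}, the slope of $X_\nu$ is $\hhat_Z(a)/\hhat_Z(b)\asymp1$. By Lemma~\ref{curves}(2), its period and bidegree are bounded. So the $X_\nu$ define a periodic correspondence over $U_Z$. By Lemma~\ref{curves}, now applied over $\C(S)$, it is defined over $\overline{\C(S)}$.

If $d^\ell\ll\delta(Z)$ fails, then $\delta(Z)=o(N)$ for $N=d^\ell$, and Theorem~\ref{independence} applies to $a,b$ on $Z$. We have just seen that its first alternative fails. The second, with $k=1$, contradicts the minimality of $\ell$.
\end{proof}

The next lemma explains why subvarieties of positive dimension can be treated: a failure of transversality along a curve imposes arbitrarily many conditions on jets.

\begin{lemma}\label{codimension}
Let $r,s\ge1$. Consider the holomorphic germs $G:(\C^m,0)\to\C^r$ such that $G=0$ and $\operatorname{rank}dG<r$ along some smooth curve through $0$. Their Taylor polynomials of order $s$ lie in an algebraic set of codimension at least $s+r$.
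\end{lemma}

\begin{proof}
After permuting the variables, the curve is a graph over the $\tau_1$-axis. Let $\mathcal I$ be its ideal. After permuting the components of $G$, there are functions $\lambda_i(\tau_1)$ with
\[
G_2,\dots,G_r\in\mathcal I,\qquad G_1+\sum_{i\ge2}\lambda_iG_i\in\mathcal I^2 .
\]
On Taylor polynomials of order $s$, these are $r(s+1)+(m-1)s$ independent linear conditions. They depend on $(m-1)s$ coefficients of the curve and on $(r-1)s$ coefficients of the $\lambda_i$. The difference is $s+r$.
\end{proof}

\begin{prop}\label{transversality}
Let $Z$ be admissible with $N=\delta(Z)\to\infty$, and let $Y$ be an admissible hull of $Z$. Suppose that $a_1,\dots,a_n$ are large on $Z$, are pairwise unrelated on $Y$, and fall into $n-r$ classes on $Z$. Then $Y$ is smooth at the generic point of $Z$, and there are $r$ polynomials in $t$ of degree $O(N)$ which vanish on $Z$ and whose differentials on $Y$ are independent at that point.
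\end{prop}

\begin{proof}
Use the field $\kappa$ and the derivations of Section~\ref{low} on $Y$. By Lemma~\ref{hull}(2), the nonzero elements of $\kappa$ are units at the generic point of $Z$. So restriction embeds $\kappa$ in $U_Z$. In particular the minor $J$ is nonzero on $Z$. Thus $Y$ is smooth at the generic point of $Z$, and the $\partial_i$ are the partial derivatives in local coordinates there. By Lemma~\ref{hull}(4), the $a_j$ are large on $Y$. We may assume $r\ge1$.

Choose a representative of each class on $Z$. For each of the other $r$ indices $j$, let $j^*$ be the index of its representative. By Lemma~\ref{relation degree}, there are $\ell$ with $d^\ell\asymp N$ and fixed polynomials $F_j\in\C[S][x,y]$, irreducible over $\C(S)$, such that
\[
G_j=F_j(x_{j,0},x_{j^*,0})
\]
vanishes on $Z$. Up to units at the generic point of $Z$, the $G_j$ are polynomials in $t$ of degree $O(N)$. Suppose that their differentials are dependent along $Z$.

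Take all $\Gamma_j$ equal to $\{|\alpha|\le n\}$. Let $\eta^k\in\J(U_Z)$ be the restriction of $\xi^k$ to $Z$, and let $W_k\subset\J$ be its locus over $\kappa$. The base points of $\eta^k$ have unbounded height on $Z$, so each is transcendental over $\C(S)$. In particular they are not critical, and $\partial F_j/\partial x$ is nonzero at the restriction of $(x_{j,0},x_{j^*,0})$.

By implicit differentiation, the restricted jet of $x_{j,0}$ is algebraic over the field generated by $\kappa$ and the restricted jets of $G_j$ and $x_{j^*,0}$. Since $\dim Z\ge1$, Lemma~\ref{codimension} applies to $(G_j)_j$ at a general point of $Z$, with $s=n$. Together these facts give
\[
\codim W_0\ge n+1 .
\]
By Lemma~\ref{degrees}, $W_k$ has the same codimension and has degree $O(d^{kn})$. By \eqref{upper}, some nonzero polynomial $Q_k$ over $\kappa$ of degree $O(d^{kn/(n+1)})$ vanishes on $W_k$.

The points $a_j$ are unrelated on $Y$, so alternative (1) of Theorem~\ref{independence} holds. Hence the coordinates of $\xi^k$ are independent over $\kappa$, and $Q_k(\xi^k)$ is a nonzero function on $Y$. It vanishes on $Z$. Clearing denominators by means of (A), we obtain a polynomial of degree at most
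\[
C\,d^{kn/(n+1)}\,d^{-k}N+o(N)
\]
that vanishes on $Z$ and not on $Y$, with $C$ independent of $k$. For a large fixed $k$, this contradicts Lemma~\ref{hull}(2).
\end{proof}

\section{Proof of the main theorem}\label{final}

It remains to count the small points together with the relations among the large ones. We use the following case of \cite[Theorem 1.3]{JX2}.

\begin{theorem}[Ji--Xie]\label{JX}
Let $S,f,a_1,\dots,a_q$ satisfy the hypotheses of Theorem~\ref{precise}, with $q\le\dim S$. Then the wedge product of the bifurcation currents of $a_1,\dots,a_q$ is nonzero on the smooth locus of $S$.
\end{theorem}

The bifurcation current of $a_j$ is the limit of $d^{-p}(f^p(a_j))^*\omega_{\mathrm{FS}}$, with locally uniform convergence of potentials. Put $H=(t)$. Wedging with the Fubini--Study form of $S$ and integrating, we find $\gamma>0$ such that for all large $p$
\begin{equation}\label{nondegenerate}
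\big(f^p(a_1)\big)\cdots\big(f^p(a_q)\big)\cdot H^{\dim S-q}\ge\gamma\, d^{pq}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{precise}]
Normalize $S$ as in Section~\ref{admissible}, and suppose that the theorem fails. For each $l\ge1$, choose countably many subvarieties, with dense union, that violate the conclusion for $\eps=1/l$. Enumerate all the resulting pairs as $(Z_\nu,l_\nu)$. The sets $\{\nu:Z_\nu\not\subset E,\ l_\nu\ge l\}$, for $E\subsetneq S$ closed and $l\ge1$, have the finite intersection property. Choose an ultrafilter containing them.

After a very general constant conjugation, $Z=(Z_\nu)$ is admissible, of some dimension $s\ge1$. Since $l_\nu\to\infty$, we reach a contradiction by proving that the points that are large on $Z$ fall into at least $n-\codim Z$ classes. Renumber so that $a_1,\dots,a_q$ are the small points.

\emph{Step 1: equations of bounded degree.}
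Let ${}^*\C$ be the ultrapower of $\C$, which is isomorphic to $\C$. The polynomials in ${}^*\C[t]$ vanishing on $Z$ form a prime ideal. It defines a variety $S'$ over ${}^*\C$, say of dimension $m'$. Equivalently, $S'$ is a sequence of irreducible varieties of bounded degree with $Z_\nu\subset S'_\nu\subset S$. Every polynomial of bounded degree vanishing on $Z$ vanishes on $S'$.

The function field of $S'$ contains $\C(S)$, and the moduli map of $S$ has finite fibers. So the family over $S'$ satisfies the hypotheses of Theorem~\ref{precise}. Therefore \eqref{nondegenerate} holds on $S'$ for any $m'$ or fewer of the marked points. For fixed $p$ these intersection numbers are constructible functions of the defining coefficients, so the inequalities hold on almost all $S'_\nu$.

In particular, every $a_j$ is large on the admissible sequence $S'$. No two of them are related on $S'$. Otherwise Lemma~\ref{relation degree} would give a relation with $\ell$ fixed, and this would hold over $\C(S)$.

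\emph{Step 2: a new embedding.}
Put $u=(f^p(a_1),\dots,f^p(a_q))$. Let $\widetilde Z\subset\widetilde S$ be the closures of the graphs of $u$ over $Z$ and $S'$, in the affine space with coordinates $(t,u)$. For each large fixed $p$, the following hold for almost all $\nu$:
\begin{itemize}
\item[(i)] $d^p\,\hhat_Z(a_j)\le1$ for $j\le q$;
\item[(ii)] $\deg\widetilde S\ge\gamma\,d^{p\min(q,m')}$;
\item[(iii)] every polynomial of degree at most $p\deg\widetilde S$ vanishing on $\widetilde Z$ vanishes on $\widetilde S$.
\end{itemize}
For each $\nu$, take the largest $p\le\nu$ for which they hold. Then $p\to\infty$, and (i)--(iii) remain true.

Let $A=(t,u)$ and $H=(t)$. By (i) we have $A\cdot H^{s-1}\ll H^s$ on $\widetilde Z$. The Khovanskii--Teissier inequality $A^s\,(H^s)^{s-1}\le(A\cdot H^{s-1})^s$ then gives
\begin{equation}\label{comparable}
\deg\widetilde Z\ll\deg Z .
\end{equation}
Since also $H\preceq A$, the points $a_{q+1},\dots,a_n$ are large on $\widetilde Z$.

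\emph{Step 3: a chain of hulls.}
Put $Y_0=\widetilde Z$. Suppose that $\widetilde Z\subset Y_l\subsetneq\widetilde S$. By (iii), $N_l=\delta(Y_l)$ exceeds $p\deg\widetilde S$. Let $Y_{l+1}$ be a hull of $Y_l$. Since $\widetilde S$ is cut out in degree $\deg\widetilde S=o(N_l)$, we have $Y_{l+1}\subset\widetilde S$. The dimension increases at each step, so we obtain admissible sequences
\[
\widetilde Z=Y_0\subsetneq Y_1\subsetneq\dots\subsetneq Y_g=\widetilde S,\qquad g\ge0 .
\]
Put $e_l=\dim Y_{l+1}-\dim Y_l$ and $\Lambda=\prod_lN_l^{e_l}$, so that $\sum e_l=m'-s$. By \eqref{comparable}, Lemma~\ref{hull}(3) and (ii),
\begin{equation}\label{degree below}
\deg Z\gg\Lambda\,d^{p\min(q,m')} .
\end{equation}

By Lemma~\ref{hull}(4), the points $a_{q+1},\dots,a_n$ are large on every $Y_l$. Relations persist under specialization. Let $r_l\ge0$ be the drop in the number of classes of these points on passing from $Y_{l+1}$ to $Y_l$, and put $R=\sum r_l$. By Step 1 there are $n-q$ classes on $Y_g$, hence $n-q-R$ classes on $Z$.

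Apply Proposition~\ref{transversality} to representatives of the classes on $Y_{l+1}$. It gives $r_l$ polynomials in $t$ alone, of degree $O(N_l)$, whose zero set in $Y_{l+1}$ has codimension $r_l$ at the generic point of $Y_l$. In particular $r_l\le e_l$. Add $e_l-r_l$ general polynomials in $(t,u)$ of degree at most $N_l$ vanishing on $Y_l$. Then $Y_l$ is a component of the common zero set.

Apply Lemma~\ref{bezout} at each step, starting from $\deg Z=H^s\cdot\widetilde Z$. Since $A\preceq Cd^pH$ on $\widetilde S$ for a fixed $C$, and $\deg S'$ is bounded, we get
\begin{equation}\label{degree above}
\deg Z\ll\Lambda\;H^{s+R}A^{m'-s-R}\cdot\widetilde S\ll\Lambda\,d^{p(m'-s-R)} .
\end{equation}
As $p\to\infty$, inequalities \eqref{degree below} and \eqref{degree above} force $\min(q,m')\le m'-s-R$. Because $s\ge1$, this means that
\[
q+R\le m'-s\le\codim Z .
\]
So the large points fall into $n-q-R\ge n-\codim Z$ classes on $Z$, as required.
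\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $V$ is a point or $\rk V=0$, nothing is atypical. Otherwise, choose a finite cover $S$ of an affine open subset of $V$ that carries a family with marked critical points. Apply Theorem~\ref{precise} to representatives of the $\rk V$ classes. It shows that the atypical subvarieties of positive dimension are not dense in $V$.

It remains to treat points not defined over $\Qbar$. Let $V'$ be the smallest subvariety of $\M_d$ defined over $\Qbar$ that contains $V$. For $x\in V(\C)$, let $Z_x$ be the smallest such subvariety containing $x$. The rank is invariant under field embeddings, so $\rk V'=\rk V$ and $\rk Z_x=\rk x$.

Write $V$ as the fiber of an irreducible $\Qbar$-variety $\mathcal V\subset V'\times B$ over a $\Qbar$-generic point $b\in B(\C)$. Over a nonempty open subset of $V'$ defined over $\Qbar$, the fibers of $\mathcal V\to V'$ have dimension $\dim B+\dim V-\dim V'$. This open set meets $V$, and for $x$ in the intersection we have
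\[
\dim B\le\operatorname{trdeg}_{\Qbar}\Qbar(x,b)\le\dim Z_x+\dim B+\dim V-\dim V' .
\]
Thus $\dim V'-\dim Z_x\le\dim V$. If such an $x$ is atypical in $V$ and is not defined over $\Qbar$, then $Z_x$ is atypical in $V'$ and has positive dimension. By the first paragraph, the closure of the union of these $Z_x$ is a proper subset of $V'$. It is defined over $\Qbar$, so it does not contain $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary}]
The closure of a set of $\Qbar$-points is defined over $\Qbar$, so (1) follows from Theorem~\ref{main}. For (2), an optimal $Z\ne V$ is atypical. Unless it is a $\Qbar$-point, it lies in one of the finitely many components of the closed set of Theorem~\ref{main}, and it is optimal there. Induction on $\dim V$ finishes the proof.
\end{proof}

\end{document}
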